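\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\def\C{\mathbb{C}}
\def\CP{\mathbb{CP}^1}
\def\l{\lambda}
\def\O{{\cal O}}
\def\E{{\cal E}}
\def\V{{\cal V}}
\def\N{{\cal N}}
\def\L{{\cal L}}
\def\n{\mathfrak{n}}
\def\h{\mathfrak{h}}
\def\sl{\mathfrak{sl}}
\def\so{\mathfrak{so}}
\def\osp{\mathfrak{osp}}
\def\tr{{\rm tr}\,}
\def\ad{{\rm ad}\,}
\def\Thpq{\Theta\left[^{\bf p}_{\bf q}\right]}
\def\qed{\hfill$\Box$\medskip}

\begin{document}

\begin{center}
{\LARGE Generic solvability of Riemann-Hilbert problems\\[2mm] and Hurwitz spaces}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

We consider the $N\times N$ Riemann-Hilbert problem with prescribed monodromy and prescribed local exponents, and ask whether it becomes solvable when the poles $t=(\l_1,\dots,\l_n)$ are put in general position. The monodromy data define a vector bundle
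\[
E_t\simeq\O(k_1)\oplus\dots\oplus\O(k_N),\qquad k_1\ge\dots\ge k_N,
\]
on $\CP$. A Fuchsian system with these data exists if and only if $E_t$ is trivial. By Malgrange's theorem \cite{Mal}, the bad positions of the poles form the zero set $(\vartheta)$ of the $\tau$-function. For quasi-permutation monodromy, Korotkin \cite{Kor} solved the problem through the Szeg\"o kernel of a branched covering, and identified $(\vartheta)$ with the zero set of a theta-constant $\Thpq(0)$ on a Hurwitz space. Neither result tells whether $(\vartheta)$ is really a divisor. It need not be: there are irreducible monodromy data, with arbitrarily many poles, for which $\tau\equiv0$ (Remark \ref{examples}).

We prove that, when the poles are numerous, this can happen for one reason only: some proper Lie subalgebra of $\sl_N$ is invariant under the monodromy and contains almost all the residues.

Suppose first that the monodromy is Zariski dense in $PGL_N$, that no residue is scalar, and that the exponents add up to zero. Then the problem is solvable for generic $t$ as soon as
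\[
n>\tfrac12(N^2-1)(N^2-6).
\]
Moreover, outside a set of codimension greater than $2n/N^4-1$, motions of the poles produce all infinitesimal deformations of $E_t$ (Theorem \ref{dense}). Outside this set the loci of given splitting type are smooth of the expected codimension, and $(\vartheta)$ satisfies an analogue of Riemann's singularity theorem:
\[
{\rm ord}_t\,\tau=\sum_i\max(k_i,0).
\]
The same theorem applies on any compact Riemann surface of genus at least two. There, moving sufficiently many poles makes the bundle stable, and its projectivization sweeps out an open subset of the moduli space.

For arbitrary irreducible monodromy we construct an invariant Lie subalgebra which contains all but a bounded number of the residues ($3N^6$ on the sphere). All deformations of $E_t$ along this subalgebra are produced by motions of the poles (Theorem \ref{general}).

Applied to Hurwitz spaces, this has two consequences. The first is a criterion for Korotkin's theta-constant not to vanish identically (Theorem \ref{theta}). The second is the generic splitting type of the bundle attached to any representation of $S_d$ on the space of simple $d$-sheeted coverings of large genus (Theorem \ref{partitions}). In particular we prove the conjecture of Bujokas and Patel \cite{BP}: all syzygy bundles of a general $d$-sheeted covering of $\CP$ of sufficiently large genus are balanced. They had proved this for the first syzygy bundle, and for all of them in genus congruent to $1$ modulo $d$.

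Let us recall what was known. If the exponents may be shifted by integers, every irreducible monodromy is realized by a Fuchsian system (Bolibruch and Kostov; see \cite{AB,BMM}). This says nothing about a given set of exponents. For given exponents and $N=2$, generic solvability is due to Bolibruch \cite{Bol}, and Heu \cite{Heu} extended the result to all curves. Biswas, Heu and Hurtubise \cite{BHH} took up higher rank. Landesman and Litt \cite{LL} showed that generic semistability fails in general. They proved it for $N<2\sqrt{g+1}$, when the curve of genus $g$ is deformed as well, and proved that consecutive Harder-Narasimhan slopes of the generic bundle differ by at most one. On the sphere this still allows the type $(1,0,-1)$. We know of no earlier general criterion for $\tau\not\equiv0$ when $N\ge3$.

Our Lemma \ref{gap} is a variant of the gap estimate of \cite{Heu,BHH,LL} and is proved by the same method. The new step is to apply it not to $E_t$ but to the bundle of traceless endomorphisms which are orthogonal to the residues at the poles. This bundle is again isomonodromic, and its degree is $-n$. We do not expect our bounds on $n$ to be optimal in $N$, and we do not classify the exceptions with few poles.

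\section{Isomonodromic families of bundles and the $\tau$-function}

Let $X$ be a compact Riemann surface of genus $g$ with canonical bundle $K$. Let $T$ be the universal covering of the space of $n$-tuples of distinct points of $X$ (of $\C$, if $X=\CP$). Take a bundle of rank $N\ge2$ on $X$ with a logarithmic connection whose poles form one such $n$-tuple. It extends to a bundle $\E$ on $X\times T$ with a flat connection which is logarithmic along the divisors $D_j=\{\l=\l_j\}$; see \cite{Mal} and \cite[\S3.4]{LL}. Near $D_j$, in a local frame and a local coordinate $\l$,
\begin{equation}\label{local}
\nabla=d-A\,\frac{d(\l-\l_j)}{\l-\l_j}-\omega ,
\end{equation}
where the matrix $A$ and the $1$-form $\omega$ are holomorphic. We call $A_j=A|_{D_j}$ the residue, and its eigenvalues the exponents. Flatness gives
\begin{equation}\label{flat}
dA_j=[\omega,A_j]\quad\hbox{on } D_j ,
\end{equation}
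so the conjugacy class of $A_j$ is constant.

We write $E_t$ for the restriction of $\E$ to $X\times\{t\}$, $\ad E_t$ for its bundle of traceless endomorphisms, and $A^\circ$ for the traceless part of a matrix $A$. The local monodromies are $M_j$, and $\Gamma\subset GL_N(\C)$ is the monodromy group. A pole is non-resonant if no two of its exponents differ by a non-zero integer. At such a pole there is a frame in which the fundamental solution is $(\l-\l_j)^{L_j}$, where $e^{2\pi iL_j}=M_j$.

Let $X=\CP$. The bundle $E_t$ is called \emph{balanced} if $k_1-k_N\le1$. Its degree is $\sum\tr A_j$. In degree zero, balanced means trivial, and then the connection is a Fuchsian system
\[
\frac{d\Psi}{d\l}=\sum_{j=1}^n\frac{A_j}{\l-\l_j}\,\Psi .
\]
If this happens for some $t$, the $\tau$-function is defined by
\[
\frac{\partial\ln\tau}{\partial\l_j}=\sum_{k\ne j}\frac{\tr A_jA_k}{\l_j-\l_k}.
\]
It is holomorphic on $T$, and its divisor is the determinantal divisor of the family $E_t(-1)$ \cite{Mal,Pal}. If $E_t$ is never trivial we put $\tau\equiv0$.

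Return to arbitrary $X$. We list the Harder-Narasimhan slopes of a bundle of rank $r$ with multiplicities, $\mu_{\max}=\nu_1\ge\dots\ge\nu_r=\mu_{\min}$, and use three standard facts.
\begin{itemize}
\item A non-zero map $F\to G$ can exist only if $\mu_{\min}(F)\le\mu_{\max}(G)$.
\item Both $\mu_{\max}$ and $\mu_{\min}$ are additive under tensor products.
\item For a holomorphic family over a manifold $Z$ there is a dense open subset of $Z$ over which the slopes are locally constant and the filtrations form holomorphic subbundles \cite{Sh}. We call its points \emph{general}.
\end{itemize}

Let $\kappa_t:T_tT\to H^1(X,\ad E_t)$ be the traceless part of the Kodaira-Spencer map. We say that the family is \emph{complete} at $t$ if $\kappa_t$ is surjective, and denote by $B\subset T$ the set of points where it is not.

\begin{lemma}\label{KS}
Under Serre duality the annihilator of the image of $\kappa_t$ is
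\[
\Phi_t=\{\varphi\in H^0(X,\ad E_t\otimes K):\ \tr\big(A_j\varphi(\l_j)\big)=0,\ j=1,\dots,n\}.
\]
\end{lemma}
{\it Proof.} The connection lifts the vector field $\partial/\partial\l_j$ to $\E$ away from $D_j$. By (\ref{local}), subtracting $A/(\l-\l_j)$ from this lift makes it holomorphic near $D_j$. Hence $\kappa_t(\partial/\partial\l_j)$ is, up to sign, the class of the principal part $A_j^\circ/(\l-\l_j)$. Its pairing with $\varphi$ is $\tr(A_j\varphi(\l_j))$. \qed

For an integer $c\ge0$ put
\[
\delta_c=c+\max(1,\,2g-2).
\]

\begin{lemma}\label{gap}
Let ${\cal W}$ be any bundle on $X\times T$ with a flat connection which is logarithmic along the $D_j$. Let $Z\subset T$ be a locally closed submanifold of codimension $c$, and $t$ a general point of $Z$. If the slopes of $W_t$ satisfy $\nu_p-\nu_{p+1}>\delta_c$, then the Harder-Narasimhan subbundle $F\subset W_t$ of rank $p$ is preserved by the connection.
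\end{lemma}
{\it Proof.} Put $Q=W_t/F$. Choose a set $J$ of $c$ indices such that the $\l_l$ with $l\notin J$ are coordinates on $Z$ near $t$. For $l\notin J$ there is a vector
\[
v=\frac{\partial}{\partial\l_l}+\sum_{j\in J}a_j\frac{\partial}{\partial\l_j}
\]
tangent to $Z$ at $t$. Since $F$ extends to a subbundle over a neighbourhood of $t$ in $Z$, the operator $\nabla_v$ induces an $\O_X$-linear map
\[
F\to Q\Big(\l_l+\sum_{j\in J}\l_j\Big).
\]
This map is zero, because $\nu_p>\nu_{p+1}+c+1$. By (\ref{local}), its polar part at $\l_l$ is the map $F_{\l_l}\to Q_{\l_l}$ induced by the residue of the connection. So the residue at $\l_l$ preserves $F_{\l_l}$ for every $l\notin J$.

Therefore the connection along $X$ induces an $\O_X$-linear map
\[
F\to Q\otimes K\Big(\sum_{j\in J}\l_j\Big).
\]
This map is zero as well, because $\nu_p>\nu_{p+1}+2g-2+c$. \qed

\section{Riemann-Hilbert problems with Zariski dense monodromy}

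Throughout, $m=N^2-1$. Define a subsheaf $\V\subset\ad\E$ by
\[
\V=\{\varphi:\ \tr(A_j\varphi)=0\hbox{ on }D_j,\ j=1,\dots,n\}.
\]
The condition at $D_j$ is empty if $A_j$ is scalar. Otherwise it defines a hyperplane in each fibre over $D_j$. So $\V$ is a vector bundle of rank $m$, the degree of $V_t$ is minus the number of non-scalar residues, and
\begin{equation}\label{PhiV}
\Phi_t=H^0(X,V_t\otimes K).
\end{equation}
In particular $B$ is a closed analytic subset of $T$, by semicontinuity.

\begin{lemma}\label{modif}
The flat connection of $\ad\E$ is logarithmic on $\V$.
\end{lemma}
{\it Proof.} Near $D_j$ use the coordinates $x=\l-\l_j,\ \l_1,\dots,\l_n$, and let $\varphi$ be a section of $\V$. On $D_j$ we have $\nabla_{x\partial_x}\varphi=-[A_j,\varphi]$, which is orthogonal to $A_j$. If $v$ is one of the other coordinate vector fields, then $\nabla_v\varphi=v(\varphi)-[\omega(v),\varphi]$. By (\ref{flat}),
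\[
\tr(A_j\nabla_v\varphi)=v\big(\tr(A_j\varphi)\big)=0\quad\hbox{on }D_j .
\]
Thus all logarithmic vector fields preserve $\V$. \qed

\begin{theorem}\label{dense}
Suppose that no residue is scalar and that $\Gamma$ acts irreducibly on $\sl_N$ by conjugation (as it does when it is Zariski dense in $PGL_N$). Then the codimension $c$ of every component of $B$ satisfies
\begin{equation}\label{bound}
n\le\tfrac12\,m(m-1)\,\delta_c+m(2g-2).
\end{equation}
\end{theorem}
{\it Proof.} Let $Z$ be the smooth part of the component, and $t\in Z$ a general point for the family $\V$. Let $\nu_1\ge\dots\ge\nu_m$ be the slopes of $V_t$. The monodromy of $V_t$ is irreducible. By Lemmas \ref{gap} and \ref{modif}, therefore, $\nu_p-\nu_{p+1}\le\delta_c$ for all $p$. The mean of the slopes is $-n/m$, so
\[
\nu_1\le-\frac nm+\frac{m-1}{2}\,\delta_c .
\]
Since $t\in B$, formula (\ref{PhiV}) gives a non-zero map $K^{-1}\to V_t$. Hence $\nu_1\ge2-2g$, and (\ref{bound}) follows. \qed

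On the sphere, (\ref{bound}) shows that $B\neq T$ for $n>\frac12(N^2-1)(N^2-6)$, and that ${\rm codim}\,B\ge2$ for $n>(N^2-1)(N^2-4)$. The next statement translates this into properties of the Riemann-Hilbert problem. It makes no assumption on $\Gamma$.

\begin{theorem}\label{sphere}
Let $X=\CP$ and $B\ne T$.

(a) The bundle $E_t$ is balanced outside a proper analytic subset of $T$. In degree zero, the Riemann-Hilbert problem is solvable for generic $t$.

(b) In $T\setminus B$, the points with a given splitting type form a submanifold, possibly empty, of codimension $\sum_{i<j}\max(0,k_i-k_j-1)$.

(c) In degree zero, ${\rm ord}_t\,\tau=\sum_i\max(k_i,0)$ for all $t\notin B$. If ${\rm codim}\,B\ge2$, then the divisor of $\tau$ is reduced, and the type at the generic point of each of its components is $(1,0,\dots,0,-1)$.
\end{theorem}
{\it Proof.} The splitting type is constant outside a proper analytic subset of $T$. There the family is locally trivial, so $\kappa_t=0$, and
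\begin{equation}\label{PhiAll}
\Phi_t=H^0(\ad E_t\otimes K)\quad\hbox{for generic }t .
\end{equation}
(This holds whether or not $B=T$.) If also $t\notin B$, this space is zero, which means $k_1-k_N\le1$. This proves (a).

Near a point $t\notin B$ the family is the pull-back, by a submersion, of the versal deformation of $E_t$. The base of the latter is an open set in $H^1({\rm End}\,E_t)$, and only its origin has the splitting type of $E_t$. This proves (b).

For (c) put $h=h^0(E_t(-1))=\sum\max(k_i,0)$. Near $t$, the function $\tau$ is a unit times the determinant of an $h\times h$ matrix vanishing at $t$. The derivative of this matrix along $v$ is the cup product with $\kappa_t(v)$, which we regard as a pairing of $H^0(E_t(-1))$ with $H^0(E_t^*(-1))$. As $\kappa_t$ is surjective, it suffices to find one class in $H^1({\rm End}\,E_t)$ whose pairing is non-degenerate. Take the class of
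\[
\sum_{s=1}^h\frac{u_s\otimes w_s}{\l-z_s},
\]
with generic points $z_s$, and generic vectors $u_s$ and covectors $w_s$ at these points. Its pairing is
\[
(f,f^*)\mapsto\sum_s w_s\big(f(z_s)\big)\,f^*(z_s)(u_s).
\]
The $h$ functionals applied to $f$ are linearly independent, and so are those applied to $f^*$. So the pairing is non-degenerate. The last assertion follows from (b), since $(1,0,\dots,0,-1)$ is the only type of degree zero and codimension one. \qed

\begin{corollary}
In the situation of Theorem \ref{dense}, let $g\ge2$ and $n>N^2(N^2-1)(g-1)$. Then $E_t$ is stable for generic $t$, and the bundles $\mathbb{P}(E_t)$ fill an open subset of the moduli space of projective bundles on $X$.
\end{corollary}
{\it Proof.} Inequality (\ref{bound}) fails for $c=0$, so the family is complete at a generic point. Stable bundles are dense in a complete family. \qed

The dependence on $g$ has the right order, since completeness requires $n\ge(N^2-1)(g-1)$.

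\begin{remark}\label{examples}\rm
Neither the condition on $\Gamma$ nor some condition on $n$ can be omitted.

Let $F$ be a logarithmic connection on $\CP$ of rank two and odd degree, with Zariski dense monodromy and any number of poles. Then $E=\ad F$ has rank three, degree zero and irreducible monodromy. For every $t$ its type is $(a,0,-a)$ with $a$ odd, so $\tau\equiv0$.

A third order Fuchsian equation with three singular points and generic exponents has Zariski dense monodromy. After a twist it defines a connection on $\O(1)\oplus\O\oplus\O(-1)$. This type cannot change, because all triples of points are projectively equivalent.
\end{remark}

\section{Riemann-Hilbert problems with arbitrary irreducible monodromy}

A $\Gamma$-invariant subspace $\n\subset\sl_N$ defines a flat subbundle of $\ad E_t$ away from the poles. As the singularities are regular, it extends to a subbundle $\N\subset\ad E_t$ on all of $X$. We say that $\n$ \emph{contains the $j$th residue} if $A_j^\circ$ lies in the fibre $\N_{\l_j}$. Orthogonality always refers to the trace form.

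\begin{theorem}\label{general}
Let $\Gamma$ be irreducible, and let $Z\subset T$ be a locally closed submanifold of codimension $c$. For every $t$ in a dense open subset of $Z$ there is a $\Gamma$-invariant Lie subalgebra $\n\subset\sl_N$ such that

(a) $\n$ contains all the residues, with at most $3N^6\delta_c$ exceptions;

(b) $\Phi_t$ is orthogonal to $\N$. Equivalently, the image of $\kappa_t$ contains the image of $H^1(X,\N)\to H^1(X,\ad E_t)$.
\end{theorem}
{\it Proof.} Let $t\in Z$ be general for both $\E$ and $\V$, and write $\delta=\delta_c$. If $\Phi_t=0$, take $\n=\sl_N$. Assume now that $\Phi_t\ne0$.

By Lemma \ref{gap} and irreducibility, the slopes of $E_t$ differ by at most $(N-1)\delta$. Hence $\mu_{\max}(\ad E_t)\le(N-1)\delta$, and
\begin{equation}\label{subs}
\deg S\le m(N-1)\delta\quad\hbox{for every subsheaf }S\subset\ad E_t .
\end{equation}
Put $R=m^2\delta+m(N-1)\delta$.

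{\it Step 1: a flat subbundle containing $\Phi_t$.} Let $\nu_1\ge\dots\ge\nu_m$ be the slopes of $V_t$. By (\ref{PhiV}), $\nu_1\ge2-2g$. Let $p$ be the least index with $\nu_{p+1}<2-2g$ and $\nu_p-\nu_{p+1}>\delta$; if there is none, put $p=m$. Then
\[
\nu_p\ge2-2g-(m-1)\delta\ge-m\delta .
\]
Let $W'\subset V_t$ be the Harder-Narasimhan subbundle of rank $p$. It has degree at least $-m^2\delta$, and it is flat by Lemma \ref{gap}. It contains the image of every map $K^{-1}\to V_t$.

Let $W$ be the saturation of $W'$ in $\ad E_t$, and put $U=W^\perp$. Both are flat subbundles, and $\Phi_t$ is orthogonal to $U$. Let $J$ be the set of $j$ for which $A_j^\circ\notin U_{\l_j}$. Since $W'=W\cap V_t$, we have $\deg W=\deg W'+|J|$. With (\ref{subs}) this gives
\[
|J|\le R .
\]
Since $\ad E_t/U\simeq W^*$, we also have $\deg U=\deg W\ge-m^2\delta$. Using (\ref{subs}) again, we see that every quotient bundle of $U$ or of $W$ has degree at least $-R$.

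{\it Step 2: a subalgebra.} Consider the horizontal map
\[
\psi:U\to{\rm Hom}(U,\ad E_t/U)=U^*\otimes W^*,\qquad\psi(u)=[u,\,\cdot\,]\ {\rm mod}\ U .
\]
Let $\N$ be its kernel. It is a flat subbundle of $U$. Its generic fibre is the intersection of the fibre of $U$ with the normalizer of that fibre, and this is a Lie algebra. So $\N$ comes from an invariant subalgebra $\n$, and (b) holds.

Let $I$ be the saturation of the image of $\psi$. By Step 1, $\mu_{\max}(U^*\otimes W^*)\le2R$. Hence $\deg I\le2mR$, while $\deg(U/\N)\ge-R$. So the map $U/\N\to I$ is an isomorphism at all but at most $(2m+1)R$ points of $X$.

Now let $j\notin J$, so that $A_j^\circ\in U_{\l_j}$. The fibre of a flat subbundle at a pole is preserved by the residue, so $[A_j,U_{\l_j}]\subset U_{\l_j}$. This says that $\psi$ kills $A_j^\circ$ in the fibre at $\l_j$. If $U/\N\to I$ is an isomorphism at $\l_j$, it follows that $A_j^\circ\in\N_{\l_j}$. The number of exceptions in (a) is therefore at most
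\[
(2m+2)R=2N^2(N^2-1)(N^2+N-2)\,\delta\le3N^6\delta .
\]
\qed

\begin{remark}\rm
Irreducibility was used only to obtain (\ref{subs}). It may be replaced by the assumption that no flat subbundle of $E_t$ has larger slope than $E_t$. On the sphere this assumption is necessary for $E_t$ to be trivial.
\end{remark}

At non-resonant poles, condition (a) can be read off from the monodromy data.

\begin{lemma}\label{nonres}
If the $j$th pole is non-resonant, then an invariant subspace $\n$ contains the $j$th residue if and only if $L_j^\circ\in\n$.
\end{lemma}
{\it Proof.} Put $x=\l-\l_j$, and use the frame in which the fundamental solution is $x^{L_j}$. In this frame the residue is $L_j$, and the fibre of $\N$ at $x\neq0$ is $x^{L_j}\n\,x^{-L_j}$.

Write $\sl_N=\mathfrak{g}_0\oplus\mathfrak{g}'$, where $\mathfrak{g}_0$ is the generalized kernel of $\ad L_j$ and $\mathfrak{g}'$ is the sum of its other generalized eigenspaces. By non-resonance, $\mathfrak{g}_0$ is the generalized eigenspace of ${\rm Ad}\,M_j$ with eigenvalue $1$. On $\mathfrak{g}_0$ the operator $\ad L_j$ is a polynomial in ${\rm Ad}\,M_j$. Hence $\n$ is the sum of a subspace $\n_0\subset\mathfrak{g}_0$, stable under $\ad L_j$, and a subspace of $\mathfrak{g}'$.

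Every fibre of $\N$, including the one at $x=0$, is then the sum of $\n_0$ and a subspace of $\mathfrak{g}'$. It remains to note that $L_j^\circ\in\mathfrak{g}_0$. \qed

\begin{corollary}\label{exact}
Let $\Gamma$ be irreducible and all poles non-resonant. Let $\h$ be the Lie algebra generated by the $\Gamma$-conjugates of the $L_j^\circ$, and ${\cal H}\subset\ad E_t$ the corresponding subbundle. Suppose that $\h$ does not change when any $3N^6\delta_c$ or fewer of the $L_j^\circ$ are omitted. Then, on a dense open subset of any submanifold of codimension at most $c$,
\[
{\rm Im}\,\kappa_t={\rm Im}\big(H^1(X,{\cal H})\to H^1(X,\ad E_t)\big).
\]
In particular, if $\h=\sl_N$, then ${\rm codim}\,B>c$.
\end{corollary}
{\it Proof.} By Lemma \ref{nonres}, the subalgebra $\n$ of Theorem \ref{general} contains $\h$. This gives the inclusion $\supset$. The opposite inclusion holds because the principal parts $A_j^\circ/(\l-\l_j)$ take values in ${\cal H}$. \qed

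On the sphere, Theorem \ref{general} and (\ref{PhiAll}) show that for generic $t$ the whole space $H^0(\ad E_t\otimes K)$ is orthogonal to $\N$. If $\n=\sl_N$, then $E_t$ is balanced. For orthogonal and symplectic algebras the consequence is as follows.

\begin{lemma}\label{forms}
Let $E$ be a bundle on $\CP$ with a non-degenerate bilinear form with values in $\O(e)$. Assume that the form is skew, or that it is symmetric and $N\ge3$. Suppose that $H^0(\ad E\otimes K)$ is orthogonal to the bundle $\osp(E)$ of endomorphisms which infinitesimally preserve the form. Then either $E$ is balanced, or the form is symmetric, $e$ is even, and $E(-e/2)$ has type $(1,0,\dots,0,-1)$.
\end{lemma}
{\it Proof.} The trace form is non-degenerate on $\osp(E)$, so $H^0(\osp(E)\otimes K)=0$. Put $a_i=k_i-e/2$; then $a_i=-a_{N+1-i}$. In the skew case $\osp(E)=({\rm Sym}^2E)(-e)$, and we get $2a_1\le1$. In the symmetric case $\osp(E)=(\Lambda^2E)(-e)$, and we get $a_1+a_2\le1$, with $a_2\ge0$. So either $a_1\le1/2$, or $a_1=1$ and $a_2=0$. \qed

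\section{Theta-constants and syzygy bundles on Hurwitz spaces}

From now on $X=\CP$. We regard $T$ as the universal covering of a connected Hurwitz space of coverings $\pi:\L\to\CP$ with branch points $\l_1,\dots,\l_n$. A branch point is simple if its monodromy is a transposition.

We begin with the problem solved in \cite{Kor}. Let $\pi$ have $N$ sheets, and fix complex vectors ${\bf p},{\bf q}$. Let $S$ be the line bundle of spinors on $\L$ with multipliers $e^{2\pi ip_k}$ and $e^{-2\pi iq_k}$ along the basic cycles. It has a non-zero section if and only if $\Thpq(0)=0$.

Put $E_t=\pi_*S\otimes\O(1)$, a bundle of degree zero. Division of spinors by $\sqrt{d\l}$ gives it a logarithmic connection with quasi-permutation monodromy. At a simple branch point which exchanges the sheets $i$ and $k$, the exponents are $1/4,-1/4,0,\dots,0$. The matrix $M_j$ fixes the other basis vectors, and on these two it acts as
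\[
Y_{ik}=a\,e_{ik}-a^{-1}e_{ki},\qquad a\in\C^*,
\]
where the $e_{ik}$ are matrix units. Thus $L_j$ is a non-zero multiple of $Y_{ik}$.

\begin{theorem}\label{theta}
Let $N\ge3$. Suppose that the coverings have monodromy group $S_N$ and more than $3N^6$ simple branch points. Then $\Thpq(0)$ does not vanish identically on $T$, unless the matrices $M_j$ preserve a non-degenerate quadratic form up to scalar factors. If all branch points are simple, it vanishes identically if and only if $\left[^{\bf p}_{\bf q}\right]$ is an odd half-integer characteristic.
\end{theorem}
{\it Proof.} At a simple branch point, $M_j^2$ is diagonal with exactly two entries $-1$. Its conjugates under $\Gamma$ separate the coordinate lines, and $\Gamma$ permutes these lines transitively. So $\Gamma$ is irreducible.

Apply Theorem \ref{general} with $c=0$. By Lemma \ref{nonres}, $\n$ contains some $Y_{ik}$. By conjugation, it contains such an element for every pair $i\ne k$. Rescale the basis so that it contains $e_{1k}-e_{k1}$ for all $k>1$. These elements generate $\so_N$. The $\so_N$-module $\sl_N/\so_N$ is irreducible, so $\n$ is $\sl_N$ or $\so_N$. In the first case $E_t$ is generically trivial, and $H^0(\L,S)=H^0(E_t(-1))=0$. In the second case $\Gamma$ normalizes $\so_N$, and so preserves the sum of squares up to scalars.

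Suppose that we are in the second case and all branch points are simple. Each $M_j$ fixes a basis vector, so it preserves the form exactly and is a signed permutation matrix. Hence ${\bf p}$ and ${\bf q}$ are half-integer. As every $L_j$ lies in $\so_N$, the form extends to a non-degenerate form on $E_t$ with values in $\O$. Lemma \ref{forms} gives $h^0(\L,S)\le1$ for generic $t$. For an even characteristic this forces $h^0(\L,S)=0$. For an odd one the theta-constant is always zero. \qed

Now let $T$ cover the Hurwitz space of connected $d$-sheeted coverings with $n$ branch points, all simple. This space is irreducible, by the theorem of Clebsch and Hurwitz. Let $\tilde\pi$ be the Galois closure of $\pi$. For a partition $\alpha$ of $d$, let $V_\alpha$ be the irreducible representation of $S_d$, let $N=\dim V_\alpha$, and put
\[
E^\alpha=(\tilde\pi_*\O\otimes V_\alpha)^{S_d}.
\]
This bundle has a logarithmic connection with monodromy $V_\alpha$. Let $s_j$ be the transposition at $\l_j$, and $V_\pm(s_j)$ its eigenspaces in $V_\alpha$. Near $\l_j$ the bundle is spanned by $V_+(s_j)$ and $(\l-\l_j)^{1/2}V_-(s_j)$. So the poles are non-resonant, and $L_j=(s_j-1)/4$.

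For a hook $\alpha=(d-k,1^k)$ this description gives $E^\alpha=\Lambda^kE^{(d-1,1)}$. The bundle $E^{(d-1,1)}$ is the dual of the Tschirnhausen bundle, which is generically balanced \cite{Bal}. So the generic type of $E^\alpha$ is known for hooks; it is usually not balanced. The following theorem covers all other partitions.

\begin{theorem}\label{partitions}
If $\alpha$ is not a hook and $n>3N^6$, then $E^\alpha$ is balanced for a general covering.
\end{theorem}

The proof uses two facts about symmetric groups. Let $\alpha'$ be the conjugate partition. If $\alpha=\alpha'$, then $V_\alpha$ has a non-degenerate form $Q$ with $Q(sv,sw)={\rm sgn}(s)Q(v,w)$.
\begin{itemize}
\item[(i)] Let $r$ be the number of diagonal boxes of $\alpha=\alpha'$. The form $Q$ is symmetric if $d-r\equiv0\pmod4$, and skew if $d-r\equiv2\pmod4$. Indeed, $Q$ is symmetric exactly when the two constituents of $V_\alpha$ under $A_d$ are real, and this is decided by Frobenius's formula \cite[Prop.~5.3]{FH}.
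\item[(ii)] (Marin \cite{Mar}.) Let $\alpha$ not be a hook. The Lie algebra generated by the transpositions acting on $V_\alpha$ contains $\sl(V_\alpha)$ if $\alpha\ne\alpha'$. If $\alpha=\alpha'$, it is the Lie algebra $\osp(V_\alpha)$ of the form $Q$.
\end{itemize}

\noindent{\it Proof of Theorem \ref{partitions}.} Apply Theorem \ref{general} with $c=0$. By Lemma \ref{nonres}, $\n$ contains the traceless part of one transposition, and hence of all of them. If $\alpha\ne\alpha'$, then $\n=\sl_N$ by (ii), and we are done.

Let $\alpha=\alpha'$, so that $\n\supset\osp(V_\alpha)$. The spaces $V_\pm(s_j)$ are isotropic for $Q$, of dimension $N/2$. So $Q$ gives a non-degenerate form on $E^\alpha$ with values in the line bundle of the sign representation, which is $\O(-n/2)$. The only partition with $N=2$ is $(2,2)$, and its form is skew. By Lemma \ref{forms} it remains to treat the case where $Q$ is symmetric and $4\mid n$. There we must show that the number
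\[
h=h^0\big(E^\alpha(n/4-1)\big),
\]
which is generically $0$ or $1$, is even.

The bundle $E^\alpha(n/4-1)$ has a non-degenerate symmetric form with values in $K$. So the parity of $h$ is constant in connected families of such bundles, by the theorem of Atiyah and Mumford \cite{Mum}. Choose a covering with monodromy $(\sigma_1,\sigma_1,\dots,\sigma_{n/2},\sigma_{n/2})$, whose pairs of branch points lie in disjoint discs. Outside the discs $E^\alpha=V_\alpha\otimes\O$. In the $i$th disc it is
\[
V_+(\sigma_i)\otimes\O\ \oplus\ V_-(\sigma_i)\otimes q_i\O,\qquad q_i=\sqrt{(\l-\l_{2i-1})(\l-\l_{2i})},
\]
where $q_i$ is single-valued near the boundary of the disc.

This gluing gives a bundle with a non-degenerate form for any choice, in each disc, of a decomposition of $V_\alpha$ into two isotropic subspaces. All the $\sigma_i$ are conjugate under $A_d$. This group preserves $Q$ and is generated by $3$-cycles, so it lies in the connected group $SO(Q)$. We can therefore deform all the decompositions into the first one. The resulting bundle is $\O^{N/2}\oplus\O(-n/2)^{N/2}$, whence
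\[
h\equiv\frac N2\cdot\frac n4\pmod2 .
\]

It now suffices to show that $4\mid N$ when $Q$ is symmetric. Let $w_i$ be the number of hook lengths of $\alpha$ divisible by $2^i$. It is also the number of rim hooks of length $2^i$ which can be removed from $\alpha$ one after another. By the hook length formula, the $2$-adic valuation of $N$ is
\[
\sum_{i\ge1}\big(\lfloor d/2^i\rfloor-w_i\big),
\]
a sum of non-negative terms (cf.\ \cite{Mac}). Since $\alpha=\alpha'$, the diagonal hooks have odd length and the others come in pairs. So every $w_i$ is even, and the $i$th term is positive whenever $\lfloor d/2^i\rfloor$ is odd.

Suppose that $4\nmid N$. As $d\ge4$, this forces $d=2^k$ or $d=2^k+1$ with $k\ge2$, and all terms with $i\ne k$ vanish. In particular $w_{k-1}=2$, so removing two rim hooks from $\alpha$ leaves at most one box. A rim hook contains at most one diagonal box, and therefore $r\le3$. Also $r\ge2$, because $\alpha$ is not a hook, and $r\equiv d\pmod2$. Hence $d-r\equiv2\pmod4$, and $Q$ is skew by (i). This completes the proof. \qed

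A covering of degree $d\ge4$ has a relative canonical embedding in a $\mathbb{P}^{d-2}$-bundle over $\CP$. Its minimal resolution is built from the syzygy bundles $\N_1,\dots,\N_{d-2}$ on $\CP$ \cite{CE}. The last of them is a line bundle. For $1\le i\le d-3$, the rank of $\N_i$ is
\[
\beta_i=\frac{i(d-2-i)}{d-1}\binom{d}{i+1}.
\]

\begin{corollary}[conjecture of Bujokas and Patel]
Let $1\le i\le d-3$. For a general $d$-sheeted covering $\L\to\CP$ of genus $g_\L$ with $2g_\L+2d-2>3\beta_i^6$, the bundle $\N_i$ is balanced. Hence all syzygy bundles of a general $d$-sheeted covering of sufficiently large genus are balanced.
\end{corollary}
{\it Proof.} Castryck, Vermeulen and Zhao \cite{CVZ} proved that, for a simply branched covering, the splitting type of $\N_i$ is that of $E^\alpha$ with $\alpha=(d-i-1,2,1^{i-1})$, up to sign and an overall shift. This partition is not a hook, $\dim V_\alpha=\beta_i$, and $n=2g_\L+2d-2$. So Theorem \ref{partitions} applies. \qed

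\end{document}
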